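\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Levi-Civita's separation problem]
{Levi-Civita's separation problem for Hamiltonians of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all Hamiltonians, polynomial or rational in the momenta and analytic in the coordinates, whose Hamilton--Jacobi equation is solvable by separation of variables. They are rational functions of iterated ratios of St\"ackel determinants. The proof rests on a classification of linear systems with intersection number one. As applications, we quantize all these systems and describe all rational integrable systems on a product of K3 surfaces with a very general symplectic form.
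\end{abstract}

\maketitle

\subsection*{Introduction}

This paper treats an old problem of analytical mechanics by means of intersection theory. The problem is to find the Hamiltonians $H(q,p)$ for which the equation $H(q,\pa W/\pa q)=E$ has a complete integral
$$
W=W_1(q_1,c)+\dots+W_n(q_n,c),\qquad c=(c_1,\dots,c_n).
$$

St\"ackel \cite{St} solved it for Hamiltonians which are quadratic and diagonal in the momenta. His answer is a ratio of two determinants whose $i$-th rows depend only on the $i$-th pair of variables. Levi-Civita \cite{LC} considered an arbitrary $H$ and reduced the problem to the nonlinear system
$$
H_{p_i}H_{p_j}H_{q_iq_j}-H_{p_i}H_{q_j}H_{q_ip_j}
-H_{q_i}H_{p_j}H_{p_iq_j}+H_{q_i}H_{q_j}H_{p_ip_j}=0,\quad i\ne j.
$$
The solutions of degree two in the momenta were determined in a long series of works, from Dall'Acqua \cite{DA} to Benenti \cite{Be} and Kalnins and Miller \cite{KM}.

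In the modern approach \cite{Sk} a separable system is given by relations $\Phi_i(q_i,p_i,c)=0$, which may depend on $c$ in any way. Relations linear in $c$ give the generalized St\"ackel systems \cite{BS}. These were quantized by Enriquez and Rubtsov \cite{ER} and by Babelon and Talon \cite{BT}. In these works linearity is a hypothesis, and in \cite{FP} it is an additional condition to be tested. To our knowledge, the polynomial solutions of Levi-Civita's system have not been classified in any degree above two.

Our main theorem (Theorem \ref{main}) gives all solutions rational in the momenta, in any number of degrees of freedom. Roughly speaking, rationality of the single function $H$ forces linearity. The variables split into blocks, and the constants can be chosen so that the relations of each block are linear in the constants of that block. The constants of earlier blocks enter as parameters. If $H$ is polynomial, the matrices of these linear systems do not involve the momenta of the block (Theorem \ref{poly}).

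The reason is geometric. The separation constants form an algebraic variety, each pair $(q_i,p_i)$ defines a divisor on it, and these $n$ divisors meet in exactly one point. We therefore classify all collections of linear systems with intersection number one (Theorem \ref{one}). For systems spanned by monomials on a torus this is the theorem of Esterov and Gusev on lattice polytopes of mixed volume one \cite{EG}. Our proof works on an arbitrary variety.

We define the relevant commuting families in Section 1, study linear systems in Section 2 and prove the main theorems in Section 3. Section 4 contains examples and applications.

\section{St\"ackel towers and commuting families}

In this section and in Section 3, $k$ is $\RR$ or $\CC$. We consider fields $F_1,\dots,F_n$ of functions of separate groups of variables, and their compositum $F_0$. There are two cases.

In the \emph{algebraic case}, $F_i=k(X_i)$, where $X_i$ is a geometrically integral variety with a Zariski dense set of $k$-points. Then $F_0=k(X_1\times\dots\times X_n)$.

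In the \emph{analytic case}, $M$ and $M_i$ are the fraction fields of the rings of convergent series $k\{q_1,\dots,q_n\}$ and $k\{q_i\}$, and
$$
F_i=M_i(p_i),\qquad F_0\subset F=M(p_1,\dots,p_n).
$$

We say that algebraically independent elements $h_1,\dots,h_n\in F_0$ form a \emph{St\"ackel tower} if there is a partition $\{1,\dots,n\}=I_1\sqcup\dots\sqcup I_r$ such that, for each $a$,
\begin{equation}\label{tower}
\sum_{j\in I_a}S_{ij}\,h_j=f_i\quad(i\in I_a),\qquad \det(S_{ij})_{i,j\in I_a}\ne0 .
\end{equation}
Here $S_{ij}$ and $f_i$ are polynomials, with coefficients in $F_i$, in the elements $h_{<a}=(h_j)_{j\in I_1\cup\dots\cup I_{a-1}}$. By Cramer's rule, the $h_j$ are obtained block by block as ratios of determinants. In particular, $h_{<a}$ depends only on the variables of the first $a-1$ blocks.

\subsection{Poisson commuting families}

The following fact is classical.

\begin{prop}\label{easy}
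In the analytic case, or if the $X_i$ are symplectic surfaces, the elements of a St\"ackel tower Poisson commute. In the analytic case, if $\det(\pa h/\pa p)\neq0$, every rational function of $h_1,\dots,h_n$ is separable near a general point.
\end{prop}

\begin{proof}
Write (\ref{tower}) as $\Phi_i(q_i,p_i,h)=0$. The matrix $(\pa\Phi_i/\pa h_j)$ is block triangular and invertible. So the $dh_j$ are combinations of the covectors $\Phi_{i,q_i}dq_i+\Phi_{i,p_i}dp_i$, which are pairwise orthogonal for the Poisson bivector. If $\det(\pa h/\pa p)\ne0$, then all $\Phi_{i,p_i}$ are nonzero. We solve for $p_i=P_i(q_i,h)$ and put $W_i=\int P_i\,dq_i$.
\end{proof}

\subsection{Quantization}

Equip $F[[\hbar]]$ with the composition law of symbols, $f*g=\sum_\alpha \hbar^{|\alpha|}\pa_p^\alpha f\,\pa_q^\alpha g/\alpha!$. For one block the next statement is the theorem of \cite{ER,BT}; compare also \cite{At}.

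\begin{prop}\label{quant}
For a St\"ackel tower in the analytic case there are pairwise commuting $\hat h_j\in F[[\hbar]]$ with $\hat h_j\equiv h_j \bmod \hbar$.
\end{prop}

\begin{proof}
Suppose that $\hat h_{<a}$ are constructed and involve only the variables of the earlier blocks. Substitute them into $S_{ij}$ and $f_i$, $i\in I_a$. The resulting elements $\hat S_{ij},\hat f_i$ commute whenever they belong to different rows. The matrix $\hat S$ is invertible, since it is so modulo $\hbar$. Define $\hat h_j$, $j\in I_a$, by $\sum_j\hat S_{ij}\hat h_j=\hat f_i$. These elements commute with $\hat h_{<a}$, because all coefficients of the system do.

Let $t_j$ be central variables and put $\Psi_i=\sum_j\hat S_{ij}(t_j-\hat h_j)=\sum_j\hat S_{ij}t_j-\hat f_i$. It commutes with the entries of all other rows. Hence, for $i<l$,
$$
0=[\Psi_i,\Psi_l]=\sum_{j<j'}\bigl(\hat S_{ij}\hat S_{lj'}-\hat S_{ij'}\hat S_{lj}\bigr)[\hat h_j,\hat h_{j'}].
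$$
Modulo $\hbar$ the matrix of this system is $\wedge^2S$. It is invertible, so the commutators vanish.
\end{proof}

\section{Linear systems with intersection number one}

In this section $k$ is any field of characteristic zero. Let $B$ be a smooth projective geometrically integral variety of dimension $n$, and $K=k(B)$. Let $V_i\subset H^0(B,L_i)$, $i=1,\dots,n$, be linear systems without base points.

\begin{thm}\label{one}
Suppose that $L_1\cdots L_n=1$. Then there are generators $h_1,\dots,h_n$ of $K$, a partition $I_1\sqcup\dots\sqcup I_r$ of $\{1,\dots,n\}$ and nonzero rational sections $g_i$ of $L_i$ with the following properties, where $K_a=k(h_j: j\in I_1\cup\dots\cup I_a)$.

{\rm(a)} If $i\in I_a$, then $V_i/g_i\subset K_{a-1}+\sum_{j\in I_a}K_{a-1}h_j$.

{\rm(b)} If $\emptyset\ne J\subsetneq I_a$, the spaces $V_i/g_i$, $i\in J$, span a space of dimension at least $|J|+2$ over $K_{a-1}$.
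\end{thm}

\subsection{Indecomposable collections}

For a set of indices $J$ let $\pi_J:B\to\prod_{j\in J}\PP(V_j^*)$ be the natural map, and put $d(J)=\dim\pi_J(B)$. We use two known facts.

The first is the \emph{positivity criterion} \cite[Theorem A]{CC}. If $T\subset B$ is an integral subvariety and $e_j\geq 0$ are integers with $\sum e_j=\dim T$, then $T\cdot\prod L_j^{e_j}>0$ if and only if $\dim\pi_J(T)\ge\sum_{j\in J}e_j$ for all $J$.

The second is the \emph{Hodge index theorem} (see \cite[\S1.6]{La}). If $\Gamma$ is a product of $n-2$ nef classes, the form $(D,D')\mapsto D\cdot D'\cdot\Gamma$ on numerical divisor classes has at most one positive eigenvalue.

From now on $L_1\cdots L_n=1$, so that $d(J)\ge|J|$ for all $J$. Call the collection \emph{indecomposable} if $d(J)>|J|$ for every nonempty proper subset $J$. Put $\gamma_j=\prod_{i\ne j}L_i$. By the positivity criterion, indecomposability means that $L_i\cdot\gamma_j>0$ for all $i,j$.

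\begin{lemma}\label{curves}
For an indecomposable collection with $n\ge2$, the classes $\gamma_j$ are numerically equal to one class $\gamma$, and $L_i\cdot\gamma=1$ for all $i$.
\end{lemma}

\begin{proof}
Let $i\ne j$ and $\Gamma=\prod_{l\ne i,j}L_l$. The integers $L_i^2\Gamma$ and $L_j^2\Gamma$ are positive, and their product is at most $(L_iL_j\Gamma)^2=1$. So both equal $1$. The class $D=L_i-L_j$ then satisfies $D^2\Gamma=DL_i\Gamma=0$. The form is negative semidefinite on $L_i^\perp$, so $D$ lies in its kernel. Finally, $D\cdot\Gamma=\gamma_j-\gamma_i$.
\end{proof}

We call $D\cdot\gamma$ the \emph{degree} of a divisor $D$. Effective divisors have nonnegative degree. Let $N\subset\Pic B$ be the subgroup generated by the prime divisors of degree zero.

\subsection{Comparison of the line bundles}

The next lemma uses a pencil, as in Weil's equivalence criteria \cite{We}. For related numerical statements see \cite{HX}.

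\begin{lemma}\label{equiv}
For an indecomposable collection with $n\ge2$ we have $L_i-L_j\in N$ for all $i,j$.
\end{lemma}

\begin{proof}
We argue by induction on $n$, over all ground fields at once. If $n=2$, then $L_1^2=1$, so $V_1$ maps $B$ birationally onto a plane. Thus $B$ is rational, and the numerical equivalence of Lemma \ref{curves} is a linear equivalence.

Let $n\ge3$ and choose $l\ne i,j$. Let $Z\subsetneq B$ be the closed set of points at which the fibre of some $\pi_J$ has dimension greater than $n-d(J)$. Take a general pencil in $V_l$. Its base locus $A$ is smooth of codimension two and has no component in $Z$. Let $\beta:\tilde B\to B$ be the blow-up of $A$, and let $Y\subset B_{k(t)}$ be the generic fibre of $\tilde B\to\PP^1$. Since $d(\{l\})\ge2$, Bertini's theorem shows that $Y$ is smooth and geometrically integral. The systems $V_b$, $b\ne l$, restrict to an indecomposable collection on $Y$ with intersection number one, since the relevant intersection numbers are unchanged. By induction, $\beta^*(L_i-L_j)$ is linearly equivalent to an integral combination of divisors of two kinds:

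(i) closures of prime divisors $E\subset Y$ of degree zero;

(ii) components of closed fibres of $\tilde B\to\PP^1$.

\noindent We examine their images under $\beta_*$.

We claim that a divisor $E$ as in (i) lies in $Z_{k(t)}$. Suppose it does not. For $J\not\ni l$ put $\delta(J)=\dim\pi_J(E)-|J|$. We have $\delta(\emptyset)=0$. Since $E$ has codimension two in $B_{k(t)}$, for nonempty $J$ we have
$$
\delta(J)\ge d(J)-2-|J|\ge-1 .
$$
Transcendence degree is submodular, so
$$
\delta(J\cap J')\le\delta(J)+\delta(J')-\delta(J\cup J').
$$
Hence the sets with $\delta=-1$ are closed under intersection. By Lemma \ref{curves} applied to $Y$, we have $E\cdot\prod_{c\ne b,l}L_c=0$ for every $b\ne l$. The positivity criterion then gives, for every $b\neq l$, a set $J_b\not\ni b,l$ with $\delta(J_b)=-1$. The intersection of these sets is empty, which is a contradiction.

Thus the closure $\tilde E$ either is contracted by $\beta$ or maps onto a divisorial component $E'$ of $Z$. In the second case $E'$ contains no component of $A$, so $\beta^*E'=\tilde E$. The degree of $E'$ then equals that of $E$, which is zero. In both cases $\beta_*\tilde E\in N$.

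Now consider (ii). Every geometric member of the pencil has degree one. So it has exactly one component of positive degree, and this component has multiplicity one. It follows that the image of any divisor of kind (ii) is a multiple of $L_l$ modulo $N$.

We obtain $L_i-L_j\equiv eL_l \bmod N$ for an integer $e$. Taking degrees gives $e=0$.
\end{proof}

\begin{prop}\label{block}
For an indecomposable collection there are generators $h_1,\dots,h_n$ of $K$ and rational sections $g_i$ such that $V_i/g_i\subset k+kh_1+\dots+kh_n$ for all $i$.
\end{prop}

\begin{proof}
For $n=1$ we have $B=\PP^1$ and $L_1=\cO(1)$. Let $n\ge2$. By Lemma \ref{equiv}, the $L_i$ become isomorphic to one line bundle $L$ on the complement $U$ of finitely many prime divisors of degree zero. Put $V=\sum_iV_i\subset H^0(U,L)$.

To bound $\dim V$ we pass to $\bar k$. General members of $V_2,\dots,V_n$ intersect transversally in a curve of class $\gamma$, which is contained in $U$. One component $C$ of this curve has $L\cdot C=1$. Since $V_1$ has no base points, $C\cong\PP^1$. Its normal bundle is $\bigoplus_{j\ge2}L_j|_C=\cO(1)^{n-1}$. Filtering sections by their order of vanishing along $C$ gives
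$$
\dim V\le\sum_{e\ge0}h^0\bigl(\PP^1,\operatorname{Sym}^e(\cO(-1)^{n-1})\otimes\cO(1)\bigr)=2+(n-1)=n+1 .
$$
(This count is standard for quasi-lines, cf.\ \cite{IN}.)

The degree of $\pi_{\{1,\dots,n\}}$ onto its image divides $L_1\cdots L_n=1$. So the ratios of elements of $V$ generate $K$, and $\dim V=n+1$. For a basis $v_0,\dots,v_n$ of $V$ we take $h_j=v_j/v_0$, and let $g_i$ be $v_0$ regarded as a rational section of $L_i$.
\end{proof}

\subsection{Proof of Theorem \ref{one}}

Let $I_1$ be a minimal nonempty set with $d(I_1)=|I_1|$. Let $K_1$ be the algebraic closure in $K$ of the function field of $\pi_{I_1}(B)$. Choose a smooth projective model $B_1$ of $K_1$ on which $\pi_{I_1}$ is regular, and blow up $B$ so that $B\to B_1$ is a morphism. Its generic fibre $B'$ is smooth and geometrically integral over $K_1$. The projection formula gives
$$
1=\Bigl(\prod_{i\in I_1}L_i\Bigr)_{B_1}\cdot\Bigl(\prod_{i\notin I_1}L_i\Bigr)_{B'} ,
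$$
so both factors equal one. The collection on $B_1$ is indecomposable by the minimality of $I_1$. Proposition \ref{block} gives (a) for this block. Property (b) follows from $d(J)\ge|J|+1$, because the ratios of elements of an $e$-dimensional space generate a field of transcendence degree less than $e$. We conclude by induction, applied to $B'$ over $K_1$. \qed

\section{Separable Hamiltonians}

We return to the setting of Section 1. The field $k$ is algebraically closed in $F_i$. Hence $F_i$ is linearly disjoint from every field $\Lambda\supset k$ which is algebraically independent of it. We will use this as follows.

\begin{lemma}\label{cut}
Let $\Lambda$ be an algebraically closed field as above, $T$ a variety over $\Lambda$, and $v_\nu$ sections of a line bundle on $T$ without common zeros. If $\varphi_\nu\in F_i$ are linearly independent over $k$, the zero set of $\sum\varphi_\nu v_\nu$ on $T_{\Lambda F_i}$ has dimension less than $\dim T$.
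\end{lemma}

\begin{proof}
The $\varphi_\nu$ remain linearly independent over $\Lambda$. So the section vanishes on a component of $T$ only if all the $v_\nu$ do.
\end{proof}

\subsection{Separated maps}

\begin{thm}\label{alg}
In the algebraic case, let $B$ be a smooth projective variety of dimension $n$ with $H^1(B,\cO_B)=0$. Let $\pi:X_1\times\dots\times X_n\dashrightarrow B$ be a dominant rational map. Suppose that its generic fibre is geometrically integral and, as a variety over $K=k(B)$, dominates none of the $(X_i)_K$. Then $K$ is generated by a St\"ackel tower.
\end{thm}

\begin{proof}
The generic fibre has codimension $n$ and lies in the product of the closures of its $n$ projections. So these are geometrically integral hypersurfaces, and the fibre is dense in their product. Let $D_i\subset X_i\times B$ be the corresponding prime divisors.

We may shrink $X_i$ and assume it smooth. The Picard scheme of $B$ is discrete and $X_i$ has a $k$-point. By the seesaw theorem, after further shrinking, $\cO(D_i)$ is pulled back from a line bundle $L_i$ on $B$. Thus $D_i$ has an equation
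$$
s_i=\sum_\nu\varphi_{i\nu}v_{i\nu},\qquad \varphi_{i\nu}\in F_i,\quad v_{i\nu}\in H^0(B,L_i),
$$
with $\varphi_{i\nu}$ linearly independent over $k$. Let $V_i$ be the span of the $v_{i\nu}$. After blowing up $B$ and removing fixed components, we may assume that the $V_i$ have no base points. This changes nothing over the generic point of $B$.

Let $T\subset B_{F_0}$ be the scheme $s_1=\dots=s_n=0$. Apply Lemma \ref{cut} successively to $s_1,\dots,s_n$. We see that $T$ is finite, so its length is $L_1\cdots L_n$. We also see that $T$ misses every proper closed subset of $B$ defined over $k$. Therefore $T$ is the fibre, over the generic point of $\prod X_i$, of the scheme $\prod_i(D_i)_K$. This scheme is integral and has function field $F_0$. Hence $T$ is a single reduced $F_0$-point, and
$$
L_1\cdots L_n=1 .
$$

Now apply Theorem \ref{one}. By (a), after clearing denominators in $h_{<a}$, the equations $s_i/g_i=0$ take the form (\ref{tower}). Their Jacobian matrix with respect to $h$ is block triangular with diagonal blocks $(S_{ij})$. It is invertible at $T$ because $T$ is reduced. So the determinants in (\ref{tower}) are nonzero.
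\end{proof}

\subsection{Hamiltonians rational in the momenta}

Let $H$ be rational in $p$, with coefficients analytic in $q$. As usual in this problem, we assume that $H$ depends on each momentum. We work near a point $(0,p^0)$ at which the denominator of $H$ and all $H_{p_i}$ are nonzero. Thus $H\in F$.

We call $H$ \emph{separable} if there are analytic germs $P_i(q_i,c)=\pa W_i/\pa q_i$, with $P(0,c^0)=p^0$ and $\det(\pa P/\pa c)(0,c^0)\ne0$, such that
\begin{equation}\label{HJ}
H\bigl(q,P_1(q_1,c),\dots,P_n(q_n,c)\bigr)=E(c).
\end{equation}
No algebraic condition is imposed on the $P_i$.

\begin{thm}\label{main}
Every separable Hamiltonian $H\in F$ has the form
$$
H=R(h_1,\dots,h_n),
$$
where $R$ is a rational function with constant coefficients and $h_1,\dots,h_n$ is a St\"ackel tower with $\det(\pa h/\pa p)\ne0$. The $h_j$ are functions of the separation constants. Conversely, every function of this form is separable near a general point.
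\end{thm}

The converse is Proposition \ref{easy}. For the direct statement, normalize the constants by $P_i(0,c)=c_i$. Then $(q,c)$ are local coordinates on the phase space. Let $\Omega\supset F$ be the field of meromorphic germs at our point. Let $K\subset F$ consist of the elements which depend only on $c$. It contains $H$ and is algebraically closed in $F$. It is linearly disjoint from $M$ over $k$, since the two fields consist of functions of different variables.

\begin{lemma}\label{const}
The field $K$ is finitely generated of transcendence degree $n$, and $p_i$ is algebraic over $M_iK$. For each small $t\in k$ the function $P_i(t,c)$ is algebraic over $K$.
\end{lemma}

\begin{proof}
Let $\xi_i$ be the derivative in $q_i$ at fixed $c$. Then $\xi_ip_j=0$ for $j\neq i$, and (\ref{HJ}) gives $\xi_ip_i=-H_{q_i}/H_{p_i}$. So the $\xi_i$ preserve $F$, and $K$ is their field of constants in $F$.

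Setting $q_i=0$ in (\ref{HJ}) gives
$$
H(q,p)\big|_{q_i=0,\;p_i=c_i}=H(q,p).
$$
The left side is a nonconstant rational function of $c_i$ over $F$. Hence $c_i$ is algebraic over $F$. Applying $\xi_j$ to its monic minimal equation, we see that the coefficients lie in $K$. Thus $K$ has transcendence degree at least $n$. The subfield $MK\subset M(p)$ is finitely generated over $M$, of transcendence degree at most $n$. By linear disjointness the same holds for $K$ over $k$.

Finally, set $q_j=0$ in (\ref{HJ}) for all $j\ne i$. This gives a nontrivial algebraic equation for $P_i(q_i,c)$ over $M_i(c)$. It remains nontrivial for each small value of $q_i$, because $H_{p_i}(0,p^0)\neq0$.
\end{proof}

\begin{lemma}\label{indep}
Let $d_i$ be the degree of $p_i$ over $M_iK$. The monomials $p^\alpha$, $0\le\alpha_i<d_i$, are linearly independent over $MK$. Moreover, $K\subset F_0$.
\end{lemma}

\begin{proof}
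Let $K'$ be the algebraic closure of $K$ in $\Omega$. Since $K$ is algebraically closed in $F$, the fields $F$ and $K'$ are linearly disjoint over $K$. So $p_i$ still has degree $d_i$ over $M_iK'$.

Suppose that $\sum m_\alpha p^\alpha=0$ with $m_\alpha\in k\{q\}\otimes K$. Write the relation as $\sum_e u_ep_1^e=0$. In the coordinates $(q,c)$, give $q_2,\dots,q_n$ any small numerical values. By Lemma \ref{const} the $u_e$ become elements of $M_1K'$, so they vanish. As the values were arbitrary, all $u_e$ are zero. Repeating this with $p_2,\dots,p_n$, we get $m_\alpha=0$.

Let $M_0$ be the compositum of the $M_i$, so that $F_0=M_0(p)$. The same monomials span $F_0K$ over $M_0K$. Therefore $F_0K\cap MK=M_0K$, and
$$
F_0K\cap M=M_0K\cap M=M_0 .
$$
The field $F_0K$ has transcendence degree $n$ over $M_0$, so it is an algebraic extension of $M_0(p)$ inside $M(p)$. By Galois theory, such an extension has the form $M'(p)$ with $M_0\subset M'\subset M$. The last display gives $M'=M_0$.
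\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{indep} there are finitely generated subfields $k(X_i)\subset F_i$ whose compositum contains $K$. We include in $k(X_i)$ the element $p_i$ and the elements of $M_i$ occurring in its equation over $M_iK$. The values of the generators give a dense set of $k$-points of $X_i$, and the compositum is the function field of $\prod X_i$.

Let $B$ be a smooth projective model of $K$. The generic fibre of $\prod X_i\dashrightarrow B$ is geometrically integral, since $K$ is algebraically closed in $F$. It does not dominate $X_i$, since $p_i$ is transcendental over $M_i$ but algebraic over $M_iK$. The inclusion $MK\subset M(p)$ shows that $B_M$ is unirational, so $H^1(B,\cO_B)=0$.

By Theorem \ref{alg}, $K=k(h_1,\dots,h_n)$ for a St\"ackel tower, and $H\in K$. The $h_j$ are algebraically independent over $M$, which means that $\det(\pa h/\pa p)\ne0$.
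\end{proof}

\subsection{Hamiltonians polynomial in the momenta}

\begin{thm}\label{poly}
If the separable Hamiltonian $H$ is polynomial in the momenta, the tower can be chosen in the form
$$
\sum_{j\in I_a}S_{ij}(q_i;h_{<a})\,h_j=f_i(q_i,p_i;h_{<a}),\qquad i\in I_a,
$$
with $f_i$ polynomial in $p_i$, and with $R$ polynomial in the $h_j$ of the last block.
\end{thm}

\begin{proof}
Start with the tower constructed above. Fix a block $I=I_a$, and put $m=|I|$ and $k'=K_{a-1}$. Give the variables of the later blocks general numerical values. By Cramer's rule, $H$ becomes an element $G\in k'(h_j:j\in I)$. It is polynomial in each $p_i$, $i\in I$, and depends on each of them. For the last block $G=H$. We view $G$ as a rational function on $\PP^m$ over $k'$, and let $Z$ be its reduced polar hypersurface.

Fix $i\in I$. The relations with indices $j\in I\setminus\{i\}$ define a line $\ell\subset\PP^m$ over the field $\Lambda$ generated by $k'$, $M_i$ and these $F_j$. It contains the generic point $h$. Note that $p_i$ is transcendental over $\Lambda$.

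\emph{The line $\ell$ misses every closed set $T$ of codimension at least two defined over $\overline{k'M_i}$.} Indeed, divide $T$ into strata $T_J$ according to the set $J\subset I\setminus\{i\}$ of those $j$ for which the point is a base point of the space of linear forms $V_j/g_j$. We have $\dim T_J\le m-|J|-2$. For $J=\emptyset$ this is the assumption, and otherwise it follows from Theorem \ref{one}(b). By Lemma \ref{cut}, the remaining $m-1-|J|$ equations of $\ell$ have no common zero on $T_J$.

In particular, $\ell$ misses the indeterminacy locus of $G$, so $G|_\ell$ has a pole at each point of $\ell\cap Z$. The $i$-th relation defines a nonconstant morphism
$$
\psi:\PP^1\to\ell,\qquad p_i\mapsto h,
$$
over $\Lambda$, and $G\circ\psi$ is a polynomial. Hence $\ell\cap Z$ is the single point $v=\psi(\infty)$, and $\psi^{-1}(v)=\{\infty\}$.

The point $v$ lies on every geometric component of $Z$. It also lies on the hyperplane defined by the leading term of the $i$-th relation as $p_i\to\infty$, and this hyperplane is defined over $k'M_i$. By the assertion in italics, $Z$ coincides with this hyperplane. Since $Z$ is defined over $k'$, we may replace the $h_j$, $j\in I$, by affine coordinates on $\PP^m\setminus Z$ over $k'$. Then $G$ is a polynomial in them. The point $v$ is now a direction $(v_j)_{j\in I}$. By the same assertion, the $v_j$ are linearly independent over $k'M_i$.

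Normalize the entries $S_{ij},f_i$ of the $i$-th row to be coprime polynomials in $p_i$ over $k'M_i$, and put
$$
\Psi(z)=\sum_{j\in I}S_{ij}(z)h_j-f_i(z).
$$
This polynomial is of degree one in the $h_j$ and has coprime coefficients. Since $K$ is purely transcendental over $k'$, Gauss's lemma shows that $\Psi$ is irreducible over $M_iK$. It has the root $p_i$. By Lemma \ref{indep} it remains irreducible over the field $MK(p_j:j\ne i)$, which contains $\Lambda$. Hence all roots of $\Psi$ are transcendental over $\Lambda$.

Suppose that the nonzero polynomial $\sum_jS_{ij}(z)v_j\in\Lambda[z]$ has a root $\rho$. The hyperplane given by the $i$-th row at $z=\rho$ contains both $v$ and the affine point $\psi(\rho)$. So it contains $\ell$, and $\Psi(\rho)=0$. This is impossible, as $\rho$ is algebraic over $\Lambda$. Thus $\sum_jS_{ij}(z)v_j$ does not depend on $z$. By the independence of the $v_j$, neither does any $S_{ij}$. It remains to clear the denominators in $h_{<a}$.
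\end{proof}

\section{Some examples and applications}

\subsection{Hamiltonians with one block}

Call a separable Hamiltonian \emph{irreducible} if no nonconstant function of its separation constants depends only on a proper subset of the pairs $(q_i,p_i)$. Its tower then has one block.

\begin{cor}\label{irr}
An irreducible separable Hamiltonian polynomial in the momenta has the form
$$
H=R\bigl(S^{-1}f\bigr),\qquad S=\bigl(S_{ij}(q_i)\bigr),\quad f=\bigl(f_1(q_1,p_1),\dots,f_n(q_n,p_n)\bigr)^t,
$$
where $R$ is a polynomial with constant coefficients and $f_i$ is polynomial in $p_i$. If $H$ is homogeneous of degree $d$, we may take $f_i=p_i^e$ for a divisor $e$ of $d$, and $R$ homogeneous of degree $d/e$.
\end{cor}

\begin{proof}
The first statement is Theorem \ref{poly}. In its proof, the direction $v$ is the $i$-th column of $S^{-1}$, and it is not a zero of the leading form of $R$. So $H$ contains the pure power of $p_i$ with exponent $\deg R\cdot\deg f_i$. If $H$ is homogeneous, all $f_i$ therefore have degree $e=d/\deg R$. Now keep only the leading terms of $R$ and of the $f_i$, and rescale the rows of $S$.
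\end{proof}

For $d=2$ we recover the classical cases: $e=2$ gives the metrics of St\"ackel, and $e=1$ gives flat metrics. Ignorable coordinates appear in the general theorem as blocks of size one with $h_i=p_i$. For every prime $d$ there are again just two irreducible types: $H=\sum_i(S^{-1})_{1i}\,p_i^d$, and forms with constant coefficients in $n$ commuting Hamiltonians linear in the momenta.

\subsection{Quantization of separable systems}

Theorem \ref{main} and Proposition \ref{quant} remove the linearity hypothesis from the quantization theorem of \cite{ER,BT} for rational Hamiltonians.

\begin{cor}
If $H\in F$ is separable, the inclusion $K\subset F$ of its field of separation constants lifts to an algebra homomorphism $K\to (F[[\hbar]],*)$.
\end{cor}

Indeed, we send $h_j$ to $\hat h_j$; every nonzero polynomial in the $\hat h_j$ is invertible. In the situation of Corollary \ref{irr} the $\hat h_j=\sum_i(S^{-1})_{ji}f_i(q_i,\hbar\pa_i)$ are differential operators, and so is $\hat H=R(\hat h)$.

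\subsection{Products of K3 surfaces}

On some phase spaces every integrable system is separable. Let $X_1,\dots,X_n$ be complex projective K3 surfaces with symplectic forms $\omega_i$, and let $\Pi_i\subset\CC$ be the group of periods of $\omega_i$. Assume that the sum $\Pi_1+\dots+\Pi_n$ is direct. This holds after multiplying the $\omega_i$ by very general constants.

\begin{thm}
Any $n$ algebraically independent Poisson commuting rational functions on $(\prod X_i,\sum\omega_i)$ are rational functions of the elements of a St\"ackel tower.
\end{thm}

\begin{proof}
Let $B$ be a smooth projective model of the algebraic closure, in $F_0$, of the field generated by these functions. It is dominated by $\prod X_i$, so $H^1(B,\cO_B)=0$. Let $Y$ be a smooth projective model of a general fibre, with projections $u_i:Y\to X_i$. The fibre is Lagrangian, so $\sum u_i^*\omega_i=0$. Integrate this equality over an integral $2$-cycle of $Y$. The $i$-th term lies in $\Pi_i$, so each term vanishes. The holomorphic forms $u_i^*\omega_i$ thus have zero periods, and are zero. Hence no $u_i$ is dominant, and Theorem \ref{alg} applies.
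\end{proof}

\subsection{An algebraic Hamiltonian}

In Theorem \ref{main} one cannot replace ``rational'' by ``algebraic''. The relations
$$
p_1=c_1+q_1c_2,\qquad p_2=c_2+q_2c_1^2
$$
define a separable Hamiltonian $H=c_1+c_2$, of degree two over $k(q,p)$. They give two-parameter families of lines and of parabolas in the $c$-plane. No nonconstant function is constant along all curves of either family, so there is no tower with two blocks. A tower with one block would straighten both families. But a local change of coordinates which keeps an open set of lines straight is projective, and it does not straighten the parabolas.

\section{Discussion and future problems}

We have shown that, for Hamiltonians rational in the momenta, St\"ackel's determinants and their iterations account for all separation of variables. We mention three questions which our results do not cover.

Analyticity in $q$ was used to work with fields of functions. It would be natural to extend Theorem \ref{main} to smooth coefficients, on a dense open set.

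One may also ask for separation on a single energy level. There are then $n$ relations but only $n-1$ constants, and a counterpart of Theorem \ref{one} for overdetermined collections is needed.

Finally, there is the noncommutative converse of Proposition \ref{quant}. For which domains $A_1,\dots,A_n$ does every commutative subfield of transcendence degree $n$ in the skew field of fractions of $A_1\otimes\dots\otimes A_n$ come, up to conjugation, from a St\"ackel tower?

\begin{thebibliography}{99}

\bibitem{At} F. V. Atkinson, \emph{Multiparameter eigenvalue problems}, Academic Press, 1972.

\bibitem{BT} O. Babelon, M. Talon, Riemann surfaces, separation of variables and classical and quantum integrability, Phys. Lett. A 312 (2003), 71--77.

\bibitem{Be} S. Benenti, Separability structures on Riemannian manifolds, Lecture Notes in Math. 836, Springer, 1980, 512--538.

\bibitem{BS} M. B\l aszak, A. Sergyeyev, Generalized St\"ackel systems, Phys. Lett. A 375 (2011), 2617--2623.

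\bibitem{CC} F. Castillo, Y. Cid-Ruiz, B. Li, J. Monta\~no, N. Zhang, When are multidegrees positive?, Adv. Math. 374 (2020), 107382.

\bibitem{DA} F. A. Dall'Acqua, Le equazioni di Hamilton--Jacobi che si integrano per separazione di variabili, Rend. Circ. Mat. Palermo 33 (1912), 341--351.

\bibitem{ER} B. Enriquez, V. Rubtsov, Commuting families in skew fields and quantization of Beauville's fibration, Duke Math. J. 119 (2003), 197--219.

\bibitem{EG} A. Esterov, G. Gusev, Systems of equations with a single solution, J. Symbolic Comput. 68 (2015), 116--130.

\bibitem{FP} G. Falqui, M. Pedroni, Separation of variables for bi-Hamiltonian systems, Math. Phys. Anal. Geom. 6 (2003), 139--179.

\bibitem{HX} J. Hu, J. Xiao, Numerical characterization of the hard Lefschetz classes of dimension two, preprint, 2023.

\bibitem{IN} P. Ionescu, D. Naie, Rationality properties of manifolds containing quasi-lines, Internat. J. Math. 14 (2003), 1053--1080.

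\bibitem{KM} E. G. Kalnins, W. Miller, Killing tensors and nonorthogonal variable separation for Hamilton--Jacobi equations, SIAM J. Math. Anal. 12 (1981), 617--629.

\bibitem{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{LC} T. Levi-Civita, Sulla integrazione della equazione di Hamilton--Jacobi per separazione di variabili, Math. Ann. 59 (1904), 383--397.

\bibitem{Sk} E. K. Sklyanin, Separation of variables: new trends, Progr. Theoret. Phys. Suppl. 118 (1995), 35--60.

\bibitem{St} P. St\"ackel, \emph{\"Uber die Integration der Hamilton--Jacobischen Differentialgleichung mittels Separation der Variabeln}, Habilitationsschrift, Halle, 1891.

\bibitem{We} A. Weil, Sur les crit\`eres d'\'equivalence en g\'eom\'etrie alg\'ebrique, Math. Ann. 128 (1954), 95--127.

\end{thebibliography}

\end{document}
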